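\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\probbox}[3]{\begin{center}\fbox{\begin{minipage}{0.95\textwidth}
{\sf #1}\\ {\em Instance:} #2\\ {\em Objective:} #3\end{minipage}}\end{center}}

\begin{document}

\title{Orientations that Preserve All Node-Connectivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Nash-Williams proved in 1960 that every graph has an orientation that keeps half of the
edge-connectivity, rounded down, of every pair of nodes. We prove a version of this theorem for
node-connectivity. Every graph $G$ on $n$ nodes has an orientation $D$ such that
$\kappa_D(u,v)\ge\lfloor\kappa_G(u,v)/\rho\rfloor$ for all pairs $u,v$, where $\rho=O(\log^{12}n)$,
and $D$ can be found in expected polynomial time. We also show that $\rho=\Omega(\log n)$ is necessary.

The orientation is drawn from a distribution that depends only on $G$. With high probability it also
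preserves the connectivity between any two given node sets, under arbitrary failures of nodes and edges.

As consequences we obtain a polylogarithmic approximation for orienting a graph to meet arbitrary
node-connectivity demands, and a bicriteria approximation for node-connectivity
{\sf Survivable Network Orientation}.
\end{abstract}

\section{Introduction}

\subsection{Problems studied and our results}

We study how much node-connectivity must be lost when the edges of a graph are oriented.
Input graphs are finite, simple and undirected, $n$ is the number of nodes, and logarithms are to base $2$.
For a graph or directed graph $H$, we write $\kappa_H(u,v)$ for the largest number of internally disjoint
paths from $u$ to $v$. For disjoint node sets $X,Y$, an {\em $XY$-path} is a path from a node of $X$ to a node
of $Y$, and $\lambda_H(X,Y)$ is the largest number of edge-disjoint $XY$-paths in $H$.

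By the Well-Balanced Orientation Theorem of Nash-Williams \cite{NW}, every graph $G$ has an orientation $D$
with $\lambda_D(u,v)\ge\lfloor\lambda_G(u,v)/2\rfloor$ for all $u,v$.
Cygan, Kortsarz, and Nutov \cite{CKN} used it to reduce edge-connectivity orientation problems with
general demands to undirected network design. They pointed out how little is known for node-connectivity,
and solved the case of one pair of nodes with the same demand in both directions.
Our main result is the orientation theorem that is needed for general node-connectivity demands.

\begin{theorem}\label{t:main}
There is $\rho=O(\log^{12}n)$ such that every graph $G$ on $n$ nodes has an orientation $D$ with
\[
\kappa_D(u,v)\ \ge\ \lfloor\kappa_G(u,v)/\rho\rfloor\qquad\mbox{for all distinct nodes }u,v .
\]
Such an orientation can be computed in expected polynomial time.
\end{theorem}

In contrast to edge-connectivity, the loss cannot be a constant.

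\begin{theorem}\label{t:lower}
For infinitely many $n$ there is a graph $G$ on $n$ nodes such that every orientation $D$ of $G$ has a pair
$u,v$ with $\kappa_G(u,v)\ge\sqrt n$ and $\kappa_D(u,v)<6\,\kappa_G(u,v)/\log n$.
\end{theorem}

Theorem~\ref{t:main} follows from a stronger statement about node sets and failures.
In it, the algorithm knows neither $X$ nor $Y$, and the failure set $F$ may be chosen after seeing $D$.

\begin{theorem}\label{t:fault}
There are $\alpha=O(\log^{12}n)$ and an expected polynomial time algorithm that, given a connected graph $G$,
returns a random orientation $D$ with the following property. Let $X,Y$ be disjoint node sets and let
$k\ge1$ be an integer. Then with probability at least $1-n^{-4k\log n}$, every set $F$ of fewer than $k$
nodes and edges satisfies
\[
\lambda_{G-F}(X,Y)\ge\alpha k\quad\Longrightarrow\quad D-F\mbox{ contains an $XY$-path.}
\]
\end{theorem}

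We apply Theorem~\ref{t:main} to two optimization problems. In both, the demands $r(u,v)$ are nonnegative
integers given for ordered pairs of distinct nodes. They need not be symmetric.

\probbox{Concurrent Node-Connectivity Orientation}
{A graph $G$ and demands $r$.}
{Orient $G$ so that the resulting directed graph $D$ maximizes $\min\{\kappa_D(u,v)/r(u,v):r(u,v)>0\}$.}

\probbox{Survivable Network Orientation {\rm (node-connectivity version)}}
{A graph $G$ with nonnegative edge-costs, and demands $r$.}
{Choose a cheapest subgraph $H$ that has an orientation $D$ with $\kappa_D(u,v)\ge r(u,v)$ for all $u,v$.}

\begin{theorem}\label{t:apx}
The following can be achieved in randomized polynomial time.
\begin{itemize}
\item[{\em (i)}] An $O(\log^{12}n)$-approximation for {\sf Concurrent Node-Connectivity Orientation}.
\item[{\em (ii)}] For a feasible instance of node-connectivity {\sf Survivable Network Orientation} with
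largest demand $r_{\max}$, a subgraph of cost $O(r_{\max}^3\log n)\cdot{\sf opt}$, together with an
orientation $D$ of it such that $\kappa_D(u,v)\ge r(u,v)/O(\log^{12}n)$ for all $u,v$.
\end{itemize}
\end{theorem}

Section~\ref{s:fault} contains the proof of Theorem~\ref{t:fault}.
Theorems \ref{t:main} and \ref{t:apx} are derived from it in Section~\ref{s:main}, and
Theorem~\ref{t:lower} is proved in Section~\ref{s:lower}.

\subsection{Earlier and related work}

Most work on node-connectivity orientations concerns graphs that are highly connected as a whole.
Thomassen \cite{T89} conjectured that every sufficiently connected graph has a $k$-connected orientation,
and with Jackson he conjectured that connectivity $2k$ is enough. He later settled the case $k=2$ \cite{T15}.
Garamv\"olgyi, Jord\'an, Kir\'aly, and Vill\'anyi \cite{GJKV} proved that connectivity $O(k^2)$ suffices, and
Bai, Bang-Jensen, and Yan \cite{BBY} lowered this to $(8+o(1))k^2$.
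Belgi and Nutov \cite{BN} showed that for $k\ge C_\varepsilon\log n$, a uniformly random orientation of a
$(2+\varepsilon)k$-connected graph is $k$-connected with high probability.
Deciding whether a $k$-connected orientation exists is NP-complete for $k\ge3$ \cite{DG}, so both of our
optimization problems are NP-hard.

These theorems do not apply to a highly connected pair inside a poorly connected graph, and a uniformly
random orientation fails there. If $u$ and $v$ are joined only by $K$ internally disjoint paths of length
$\lceil 2\log K\rceil$, then it has a $uv$-path with probability at most $1/K$.

The closest results on local connectivities are the following.
T.~Kir\'aly and Lau \cite{KL} proved that a $2k$-element-connected terminal set can be made $k$-element-connected
from a root by an orientation, and gave hardness results for related problems. In element-connectivity the
terminals cannot fail. Z.~Kir\'aly and Szigeti \cite{KS} proved that an Eulerian graph has an orientation that
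stays well-balanced after the deletion of any one node. Fukunaga \cite{Fu} studied orientations that preserve
edge-connectivity between node sets. We know of no earlier polylogarithmic bound on the loss for all local
node-connectivities in general graphs.

Our proof uses several known ideas: the cycle separators of Kao \cite{Kao}, heavy path decompositions \cite{ST},
and the fact that a nowhere-zero flow gives an orientation with balanced cuts.
The use of a hierarchy of logarithmic depth whose low-degree parts break into few pieces under failures
comes from the connectivity oracles of Duan and Pettie \cite{DP}.
Theorem~\ref{t:lower} builds on the known logarithmic loss for {\sf Maximum Pairs Orientation} on trees \cite{E+}.
Apart from Menger's Theorem, the only external result needed for Theorems \ref{t:main} and \ref{t:fault} is the
following.

\begin{theorem}[Seymour \cite{Se}; see Younger \cite{Yo} for an algorithm]\label{t:six}
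For every graph without bridges one can find in polynomial time an orientation that carries a circulation
with all values in $\{1,\ldots,5\}$.
\end{theorem}

\section{Algorithm for fault-tolerant orientation (Theorem~\ref{t:fault})}\label{s:fault}

Let $G=(V,E)$ be connected. We may assume $n\ge4$, since for smaller $n$ the statement is vacuous when $\alpha>3$.
We use the parameters
\[
L=\lfloor\log n\rfloor+1,\qquad p=\frac1{2L},\qquad R=64L^2,\qquad \Delta=4L^2R,
\]
\[
\gamma=\frac1{3072L},\qquad \beta=\frac{4\Delta L}{\gamma^2},\qquad \alpha=36\Delta L\beta=O(L^{12}).
\]

We will construct a connected spanning subgraph $J$ in which every node meets at most $\Delta$ edges that are not
bridges. These edges are oriented by Theorem~\ref{t:six}, and the degree bound lets us treat them as two-way edges.
The bridges of $J$ get correlated random directions, and the remaining edges get independent ones.
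In the analysis we turn many edge-disjoint paths of $G$ into many edge-disjoint paths that lie in $J$ except for
their end edges. It is exponentially unlikely that all of these fail, which allows a union bound over the failure sets.

\subsection{The subgraph $J$}

The first lemma is due to Kao \cite{Kao}; we include the short proof.

\begin{lemma}\label{l:sep}
In a connected graph $H$ on $h$ nodes one can find in polynomial time a subgraph $C$, which is a single node or a
cycle, such that every component of $H-V(C)$ has at most $h/2$ nodes.
\end{lemma}
\begin{proof}
Call a subgraph {\em halving} if deleting its nodes leaves only components with at most $h/2$ nodes.
Start at the root of a depth-first search tree, and move to a child with more than $h/2$ nodes in its subtree as long as
there is one. This gives a halving path. Remove end nodes while the path stays halving, and let $\pi$ be the result.
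If $\pi$ is a single node we are done. Otherwise let $x,y$ be its ends.
The graph $H-(V(\pi)\setminus\{x\})$ has a component with more than $h/2$ nodes, and this component contains $x$.
The same holds for $y$. These two components share a node, which is not on $\pi$.
The component of $H-V(\pi)$ that contains this node is adjacent to both $x$ and $y$.
Hence $\pi$ extends to a cycle, and this cycle is halving. \qed
\end{proof}

Apply Lemma~\ref{l:sep} to $G$, and then recursively to each remaining component.
The chosen nodes and cycles are called {\em bags}. They partition $V$, and the recursion arranges them in a rooted tree.
Let $G_b$ be the connected induced subgraph in which the bag $b$ was chosen. Its nodes are those of $b$ and of the
descendants of $b$. Ancestors are always meant to be proper. We will use two facts:
\begin{itemize}
\item A path from the root to a leaf has at most $L$ bags.
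\item Every edge that leaves $G_b$ ends in an ancestor of $b$.
\end{itemize}

Let $M$ be the multigraph obtained from $G$ by contracting every bag and deleting loops, and let $M_b$ be the set
consisting of $b$ and its descendants. For an ancestor $a$ of $b$, the pair $(b,a)$ is {\em linked} if
$M[M_b\cup\{a\}]$ contains $R$ edge-disjoint $ba$-paths. If $b$ is linked to some ancestor, let $\varphi(b)$ be the
lowest one, and fix $R$ edge-disjoint simple paths from $b$ to $\varphi(b)$ in $M[M_b\cup\{\varphi(b)\}]$.
These are the {\em legs} of $b$. The spanning subgraph $J$ of $G$ consists of the following edges:
\begin{itemize}
\item the edges of every bag that is a cycle;
\item for every non-root bag $c$, one edge $e_c$ that joins $G_c$ to the parent of $c$;
\item for every leg, all of its edges except the last one.
\end{itemize}

\begin{lemma}\label{l:J}
The graph $J\cap G_b$ is connected for every bag $b$. Every node is incident to at most $\Delta$ edges of $J$ that are
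not bridges of $J$.
\end{lemma}
\begin{proof}
The first claim follows by induction from the leaves, using the edges $e_c$.
For the second, let $x$ be a node of a bag $v$, and let $U$ consist of $v$ and its ancestors.
The bags in $U$ have at most $LR$ legs in total.

The node $x$ meets at most two edges of the first kind. The edges contributed by the legs of $b$ lie in $G_b$, so
only bags in $U$ contribute such edges at $x$, and there are at most $2LR$ of them.
An edge $e_c$ at $x$ either has $c\in U$, which gives at most $L$ edges, or $c$ is a child of $v$.

Suppose that $c$ is a child of $v$ and $e_c$ is not a bridge. Then another edge of $J$ leaves $G_c$, and it ends in a
bag of $U$. This edge is $e_b$ for some $b\in U$, or it lies on a leg of some $b\in U$. A leg is a simple path in $M$, so
at most $2L$ of its edges meet bags of $U$. Different children give different edges, so there are at most $L+2L^2R$
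such children. The total is at most $2+2LR+2L+2L^2R\le\Delta$. \qed
\end{proof}

\subsection{The orientation}

The edges of $J$ that are not bridges of $J$ are called {\em firm}, and the components of the spanning subgraph that they
form are called {\em blobs}. Every bag lies within one blob. Contracting the blobs turns $J$ into a tree $T$, whose
edges are the bridges of $J$. Root $T$ arbitrarily. At every blob other than the root and the leaves, declare one edge to a
child with a largest subtree {\em heavy}. All other edges of $T$ are {\em light}.
A path that descends from the root has at most $L$ light edges.
A {\em branch} is a light edge together with the maximal path of heavy edges that continues it downwards.
The branches partition the edges of $T$. The orientation $D$ is defined as follows.

\begin{enumerate}
\item Orient the firm edges as in Theorem~\ref{t:six}.
\item Make each light edge {\em active} with probability $p$, and give it a {\em proposal}, which is up or down with equal
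probability. Then orient $T$ from the top. A light edge follows its proposal if it is active, or if the nearest light edge
above it is active. Every other edge of $T$ takes the direction, up or down, of the edge just above it.
Here we imagine an inactive light edge, directed down, above the root.
\item Orient every edge outside $J$ by a fair coin.
\end{enumerate}
All random choices are independent. The edges of a branch all get the same direction.
Let $D^*$ be the mixed graph obtained from $D$ by allowing the firm edges to be used in both directions.
The next lemma lets us work with $D^*$ in place of $D$.

\begin{lemma}\label{l:firm}
Let $F$ be a set of nodes and edges such that $D-F$ has no $XY$-path. Then by adding at most $5\Delta|F|$ edges to $F$
we can obtain a set $\Phi$ such that $D^*-\Phi$ has no $XY$-path.
\end{lemma}
\begin{proof}
Let $A$ be the set of nodes reachable from $X\setminus F$ in $D-F$. Every firm arc that leaves $A$ belongs to $F$ or has
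its head in $F$. By Lemma~\ref{l:J} there are at most $\Delta|F|$ such arcs, so the circulation carries at most
$5\Delta|F|$ units out of $A$. Hence at most $5\Delta|F|$ firm arcs enter $A$. Add them to $F$.
Then no edge of $D^*-\Phi$ can be used to leave $A$. \qed
\end{proof}

An {\em arm} is a vertical path of $T$ that has no edges, or whose top edge is light.

\begin{lemma}\label{l:arm}
Prescribe a direction for a nonempty arm, and fix the random choices of all light edges above it.
\begin{itemize}
\item[{\em (i)}] With probability at least $p/8$, the top edge of the arm is active and the whole arm gets the prescribed direction.
\item[{\em (ii)}] Suppose that the nearest light edge above the arm is active, or that the edge just above the arm has the
prescribed direction. Then the whole arm gets this direction with probability at least $1/4$.
\end{itemize}
\end{lemma}
\begin{proof}
Note that $(1-p)^L\ge1/2$. For (i), it suffices that the first light edge of the arm is active, that its other light edges are
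inactive, and that the first two proposals are right. For (ii), it suffices that all its light edges are inactive and that the
first proposal is right. \qed
\end{proof}

Let ${\cal E}$ be the following event: for every linked pair $(b,a)$, the nodes of $b$ and $a$ are all reachable from each
other in $D^*$ by paths that stay inside $G_a$. It can be tested in polynomial time.
{\em The algorithm repeats steps 2 and 3 until ${\cal E}$ holds, and returns $D$.}
Until the last paragraph of this section, probabilities refer to a single trial.

\begin{lemma}\label{l:E}
$\Pr[{\cal E}]\ge1/2$.
\end{lemma}
\begin{proof}
Consider a bag $b$ that has legs. By adding edges of bags, each leg becomes a path of $G$ that lies in $J$, except possibly
for its last edge. The bridges of $J$ on these paths form $R$ edge-disjoint paths of $T$, possibly without edges, that start at the
blob containing $b$. At most one of them starts upwards and at most one starts with a heavy edge, so at least $R-2$ are arms.

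Fix the random choices above that blob. By Lemma~\ref{l:arm}(i), and allowing a factor $1/2$ for the last edge, each of these
$R-2$ legs can be traversed in $D^*$ from $b$ to $\varphi(b)$ with probability at least $p/16=1/(32L)$.
These events are independent. The same is true for the opposite direction.
Thus, except with probability $2n\,e^{-(R-2)/(32L)}\le2^{L+1}e^{1-2L}\le1/2$, the condition in ${\cal E}$ holds for all
pairs $(b,\varphi(b))$.

It then holds for every linked pair $(b,a)$, by induction on the distance from $b$ to $a$ in the tree of bags.
Indeed, if $c=\varphi(b)\ne a$, then $c$ lies between $b$ and $a$. In $M[M_c\cup\{a\}]$ the bag $b$ is $R$-edge-connected to
both $c$ and $a$. Hence $(c,a)$ is linked, and we can combine the pairs $(b,c)$ and $(c,a)$. \qed
\end{proof}

\subsection{Paths that lie almost entirely in $J$}

A {\em route} is a path of $G$, with a designated first and last node, all of whose edges except possibly the first and the last
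belong to $J$. A single node is also a route.

\begin{lemma}\label{l:routes}
Let $\Phi$ be a set of at most $f$ nodes and edges, and fix $t$ edge-disjoint routes in $G-\Phi$.
The probability that $D^*-\Phi$ has no path from the set of their first nodes to the set of their last nodes is at most
$e^{f-\gamma t}$.
\end{lemma}
\begin{proof}
Put $q=p/32$, so that $\gamma=q/48$. We first consider $s$ edge-disjoint routes that lie entirely in $J-\Phi$, and show that the
probability is at most $e^{f-qs/6}$.

The bridges of such a route form a path in $T$. Its {\em stem} is its maximal subpath of heavy edges that descends from its highest
blob; the stem may have no edges. The route first ascends an arm, its {\em entry arm}, then traverses its stem in one of the two
directions, and then descends an arm, its {\em exit arm}. Both arms hang from ends of the stem.
We group the routes into {\em units} of three types.
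\begin{itemize}
\item[(a)] A route whose stem has no edges.
\item[(b)] A route with a nonempty stem on a branch $Q$, where no other stem has an edge on $Q$.
\item[(c)] Two routes with consecutive nonempty stems on a branch $Q$. If $Q$ carries $j\ge2$ nonempty stems, we sort them along
$Q$ and form $\lfloor j/2\rfloor$ disjoint consecutive pairs. The {\em span} of such a unit is the shortest subpath of $Q$ that
contains both stems.
\end{itemize}
There are at least $s/3$ units. A unit {\em owns} the light edges on its routes, and a unit of type (b) also owns the top edge of
its branch $Q$.

We now discard some units. If the extra edge of a type (b) unit $W$ lies on a route of a unit $W'$, draw a pointer from $W$ to $W'$.
Each unit has at most one pointer, and the routes of $W'$ reach strictly higher in $T$ than the route of $W$.
So the pointers form a forest. Color it properly with two colors and keep the larger class. Now no edge has two owners.
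Next, discard every type (c) unit whose span has a bridge in $\Phi$, or a blob that contains a node or an edge of $\Phi$.
The spans are edge-disjoint and consist of heavy edges, and a blob meets at most two heavy edges.
So at least $s/6-2f$ units remain.

The {\em apex} of a unit is the highest blob on its routes, except that for type (b) it is the upper end of $Q$.
First reveal the random choices of the light edges that have no owner. Then reveal those of the units, one unit at a time, in order of
nondecreasing depth of the apex. When the turn of a unit comes, its own choices are still unrevealed.
All choices above its apex are known, since an owner of an edge above that apex has a higher apex.
We claim that with conditional probability at least $q$ the unit now yields a path as in the lemma.

In type (a), it suffices that the entry arm is directed up and the exit arm down. They have the same edge just above them, so
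Lemma~\ref{l:arm}(ii) applies to one of them. Apply Lemma~\ref{l:arm}(i) to the other. The probability is at least
$(1/4)(p/8)=q$. Here and below, an arm without edges imposes no condition.

In type (b), consider the longer arm that starts with the top edge of $Q$, follows $Q$ to the lower end of the stem, and continues
along the arm of the route that hangs there. By Lemma~\ref{l:arm}(i), with probability at least $p/8$ it gets the direction in which
the route traverses its stem, and its top edge is active. Then Lemma~\ref{l:arm}(ii) applies to the other arm of the route.
So the route can be traversed with probability at least $q$.

In type (c), the direction of $Q$ is already known. Name the two routes $\pi$ and $\pi'$ so that the stem of $\pi$ comes first in
this direction. The entry arm of $\pi$ and the exit arm of $\pi'$ both have an edge of $Q$ just above them.
As in type (a), with probability at least $q$ the former is directed up and the latter down.
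Then we can follow $\pi$ until it reaches its stem, move along the span to the exit arm of $\pi'$, and follow $\pi'$ to its end.
This walk avoids $\Phi$, because the bridges and blobs of the span do.

This proves the claim. All units therefore fail with probability at most $e^{-q(s/6-2f)}\le e^{f-qs/6}$.

For general routes, first reveal the directions of the edges outside $J$. Each route, independently and with probability at least
$1/4$, has all such edges directed forwards. Let $s$ be the number of these routes. Remove from them the edges outside $J$, and
apply the bound just proved to the remaining paths. The failure probability is at most
\[
e^f\,{\mathbb E}\big[e^{-qs/6}\big]\ \le\ e^f\Big(1-\frac{1-e^{-q/6}}4\Big)^t\ \le\ e^{f-qt/48},
\]
as required. \qed
\end{proof}

\subsection{Arbitrary paths}

The following lemma is the main step.

\begin{lemma}\label{l:main}
Let $\Phi$ be a set of at most $f$ nodes and edges, and suppose that $\lambda_{G-\Phi}(X,Y)\ge m\ge1$. Then
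\[
\Pr[\,{\cal E}\mbox{ holds and $D^*-\Phi$ has no $XY$-path}\,]\ \le\ e^{2fL-m/\beta}.
\]
\end{lemma}
\begin{proof}
Fix $m$ edge-disjoint $XY$-paths in $G-\Phi$. Let $A$ be the random set of nodes reachable from $X\setminus\Phi$ in $D^*-\Phi$.

\smallskip\noindent{\em Pieces.}
A bag $b$ is {\em hit} if $G_b$ contains a node of $\Phi$ or an end of an edge of $\Phi$, and is {\em clean} otherwise.
Descendants of clean bags are clean. The ends of an edge lie in the same bag or in a bag and one of its ancestors, so at most
$fL$ bags are hit. Deleting $\Phi$ breaks the hit bags, which are cycles or single nodes, into at most $fL+f$ connected {\em pieces}.
Since the edges of bags are firm, each piece and each clean bag is either contained in $A$ or disjoint from $A$.

Label every piece {\em in} or {\em out}; there are at most $2^{f(L+1)}$ ways to do so. Fix one labeling.
Let ${\cal F}$ be the event that ${\cal E}$ holds, $A\cap Y=\emptyset$, and the pieces labeled in are exactly those contained in $A$.
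Since $2^{f(L+1)}e^f\le e^{2fL}$, it suffices to prove that
\begin{equation}\label{e:F}
\Pr[{\cal F}]\le e^{f-m/\beta}.
\end{equation}

\smallskip\noindent{\em Segments.}
Give each node of a piece the label of that piece. Also label the nodes of $X\setminus\Phi$ in, and the nodes of $Y\setminus\Phi$ out.
If some node gets both labels, then ${\cal F}$ is empty. Otherwise, from each of the $m$ paths choose a subpath that goes from a node
labeled in to a node labeled out and has no labeled inner node. We call these $m$ subpaths {\em segments}.
On ${\cal F}$, every segment starts in $A$ and ends outside $A$.
The {\em core} of a segment is obtained by deleting those of its two end nodes that lie in hit bags.
All nodes of a core lie in clean bags. A segment with an empty core is a single edge.

Walk along a nonempty core from one of its ends. Let $b_0$ be the bag of the first node, and let $b_{i+1}$ be the bag of the first node
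outside $G_{b_i}$, as long as there is one. Then $b_{i+1}$ is an ancestor of $b_i$.
We call $b_0,b_1,\ldots$ the {\em records} from that end. The last record is the unique bag $v$ that meets the core and for which $G_v$
contains the core. It is the same from both ends, and is called the {\em top} of the segment.

If $v$ is clean, then by Lemma~\ref{l:J} any path in $G_v$ can be replaced by a path in $J\cap G_v$ with the same ends, and the new path
avoids $\Phi$. We call this {\em rerouting in $G_v$}. Put $N=\gamma m/(4\Delta)$, so that $\gamma N/L=m/\beta$.

\smallskip\noindent{\em Case 1: there are at least $N$ distinct tops.}
At least $N/L$ of them have the same depth, and their graphs $G_v$ are pairwise disjoint.
For each such $v$, take one segment with top $v$ and reroute its core in $G_v$.
The other edges of these segments have an end in a hit bag, so they lie in none of the graphs $G_v$.
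We obtain at least $N/L$ edge-disjoint routes in $G-\Phi$ that, on ${\cal F}$, start in $A$ and end outside $A$.
Lemma~\ref{l:routes} gives (\ref{e:F}).

\smallskip\noindent{\em Case 2: there are fewer than $N$ distinct tops.}
Split ${\cal F}$ into at most $2^N$ events according to which tops are contained in $A$, and let ${\cal F}'$ be one of them.
We will construct at least $m/(2\Delta)$ edge-disjoint routes in $G-\Phi$ that, on ${\cal F}'$, start in $A$ and end outside $A$.
The routes will depend on ${\cal F}'$ but not on the random choices.

A clean bag $v$ is {\em big} if more than $\Delta$ segments have an end of their core in $G_v$, and is {\em small} otherwise.
Clean ancestors of big bags are big. There are at most $2m/\Delta$ big bags of each depth, hence at most $2mL/\Delta$ in total.

Discard a segment if, from one of its ends, it has consecutive records $b,a$ such that $b$ is big and $(b,a)$ is not linked.
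A segment with consecutive records $b,a$ yields a $ba$-path in $M[M_b\cup\{a\}]$, and the segments are edge-disjoint.
So a pair that is not linked causes fewer than $R$ discards, and the number of discarded segments is at most
$(2mL/\Delta)\cdot L\cdot R=m/2$. Each remaining segment gives a route, as follows.
\begin{itemize}
\item If the core is empty, the segment is itself a route.
\item If the top $v$ is small, reroute the core in $G_v$.
\item Suppose that the top $v$ is big, and is disjoint from $A$ on ${\cal F}'$. Let $b_i$ be the first big record from the start of the
core. From $b_i$ on, all pairs of consecutive records are linked. Since ${\cal E}$ holds and $G_v$ avoids $\Phi$, the bag $b_i$ is also
disjoint from $A$. Cut the segment at its first node in $b_i$, and keep the initial part.
If $i=0$, this part has at most one edge and is a route.
If $i>0$, it consists of at most one edge from a hit bag, a path in $G_{b_{i-1}}$, and an edge into $b_i$.
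Reroute the middle path in $G_{b_{i-1}}$, and note that $b_{i-1}$ is small.
\item If the top is big and is contained in $A$ on ${\cal F}'$, do the same from the other end. We keep a final part of the segment, which
starts in $A$.
\end{itemize}

Whenever we rerouted, we did so in a graph $G_b$ that contains an end of the core, with $b$ small.
The {\em home} of that route is the highest small bag among $b$ and its ancestors.
The graphs $G_c$ of distinct homes $c$ are disjoint, and each home belongs to at most $\Delta$ routes because it is small.
Keep one route for each home, and all routes that have no home. At least $m/(2\Delta)$ routes are kept.
An edge of a kept route either lies in the graph $G_c$ of its home, or is an edge of its own segment with an end in a hit or big bag.
An edge of the second kind lies in the graph of no home. Hence the kept routes are edge-disjoint.

By Lemma~\ref{l:routes}, $\Pr[{\cal F}']\le e^{f-\gamma m/(2\Delta)}=e^{f-2N}$. Therefore
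$\Pr[{\cal F}]\le2^Ne^{f-2N}\le e^{f-N}$, which implies (\ref{e:F}). \qed
\end{proof}

We can now prove Theorem~\ref{t:fault}. Fix $X,Y,k$, and put $f=6\Delta k$, so that $\alpha k=6fL\beta$.
Suppose that some set $F$ of fewer than $k$ nodes and edges violates the implication in the theorem.
By Lemma~\ref{l:firm}, there is a set $\Phi$ with $|\Phi|\le f$ such that $D^*-\Phi$ has no $XY$-path.
As $\Phi\setminus F$ consists of edges,
\[
\lambda_{G-\Phi}(X,Y)\ \ge\ \alpha k-f\ \ge\ 5fL\beta .
\]
There are at most $(n+|E|+1)^f\le n^{2f}\le e^{2fL}$ sets of at most $f$ nodes and edges.
By Lemma~\ref{l:main}, the probability that ${\cal E}$ holds and a violating set $F$ exists is at most
\[
e^{2fL}\cdot e^{2fL-5fL}\ =\ e^{-fL}\ \le\ n^{-f}.
\]

The algorithm returns $D$ conditioned on ${\cal E}$. By Lemma~\ref{l:E}, it makes at most two trials in expectation, and its failure
probability is at most $2n^{-f}\le n^{-4k\log n}$. This establishes Theorem~\ref{t:fault}.

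\section{Algorithms for node-connectivity demands (Theorems \ref{t:main} and \ref{t:apx})}\label{s:main}

We begin with Theorem~\ref{t:main}, taking $\rho=\alpha+1$. The components of $G$ can be treated separately, so let $G$ be connected
with $n\ge2$. Let $D$ be the orientation of Theorem~\ref{t:fault}. Consider a pair $u,v$ with
$k=\lfloor\kappa_G(u,v)/\rho\rfloor\ge1$, and suppose that $\kappa_D(u,v)<k$.
By Menger's Theorem, there is a set $F$ of fewer than $k$ elements such that $D-F$ has no $uv$-path, where $F$ consists of nodes other
than $u,v$ and possibly the edge $uv$. Each element of $F$ lies on at most one path of an internally disjoint family, so
\[
\lambda_{G-F}(u,v)\ \ge\ \kappa_G(u,v)-k\ \ge\ \alpha k .
\]
By Theorem~\ref{t:fault}, this happens with probability at most $n^{-4}$. Thus all pairs are satisfied with probability at least
$1-n^{-2}$. We test this by maximum flow computations and repeat if necessary. Theorem~\ref{t:main} follows.

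Because of the rounding, Theorem~\ref{t:main} promises nothing to pairs of connectivity below $\rho$. The next lemma takes care of them.
As in \cite{CKN}, for a set $P$ of ordered pairs, a graph is {\em $P$-orientable} if one of its orientations has a $uv$-path for every
$(u,v)\in P$. This can be tested, and such an orientation found, in polynomial time \cite{HM,CKN}.

\begin{lemma}\label{l:P}
If $G$ is $P$-orientable, then in expected polynomial time one can find an orientation $D$ with
$\kappa_D(u,v)\ge\kappa_G(u,v)/(2\rho)$ for all $(u,v)\in P$.
\end{lemma}
\begin{proof}
Take the orientation of Theorem~\ref{t:main}, and keep the directions of the edges inside its strongly connected components.
Contracting these components preserves $P$-orientability. So we can orient the other edges such that the resulting orientation $D$ has a
path for every pair in $P$. This is enough for the pairs with $\kappa_G(u,v)<\rho$.
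If $\kappa_G(u,v)\ge\rho$, then $u$ and $v$ were in one strongly connected component, which contained all directed $uv$-paths.
These paths survive, and $\lfloor x\rfloor\ge x/2$ for $x\ge1$. \qed
\end{proof}

To prove Theorem~\ref{t:apx}, let $P=\{(u,v):r(u,v)>0\}$. In part (i), the optimum is $0$ if $G$ is not $P$-orientable.
Otherwise Lemma~\ref{l:P} gives ratio $2\rho$, since no orientation has more than $\kappa_G(u,v)$ internally disjoint $uv$-paths.

For part (ii) we use two known algorithms. The randomized algorithm of Chuzhoy and Khanna \cite{CK} approximates within
$O(r_{\max}^3\log n)$ the cheapest undirected subgraph $H_1$ with $\kappa_{H_1}(u,v)\ge\max\{r(u,v),r(v,u)\}$ for all $u,v$.
The algorithm of \cite{CKN} for {\sf Steiner Forest Orientation} approximates within $4$ the cheapest $P$-orientable subgraph $H_2$.
An optimal solution of our instance is feasible for both problems. So the union of the two computed subgraphs has cost
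$O(r_{\max}^3\log n)\cdot{\sf opt}$. Applying Lemma~\ref{l:P} to this union proves part (ii).

\section{A logarithmic lower bound (Theorem~\ref{t:lower})}\label{s:lower}

It is known that for some pairs in a tree, every orientation connects only a logarithmically small fraction of them \cite{E+}.
We need this fact in the following form.

\begin{lemma}\label{l:tree}
There is a probability distribution on ordered pairs of distinct leaves of the complete binary tree of height $h\ge1$ such that every
orientation of the tree has a directed path for the random pair with probability at most $1/h$.
\end{lemma}
\begin{proof}
Choose uniformly a height $j\in\{1,\ldots,h\}$, a node $w$ of height $j$, and an order of the two children of $w$.
Then choose uniformly a leaf $u$ in the subtree of the first child and a leaf $v$ in the subtree of the second.

Fix an orientation. Among the leaves below an inner node $w$, let $x(w)$ be the fraction that can reach $w$, and $y(w)$ the fraction
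reachable from $w$. Put $\sigma(w)=x(w)+y(w)$ and $\mu(w)=\min\{x(w),y(w)\}$.
Given $w$, a $uv$-path can exist only if one child edge of $w$ is directed up and the other down.
In that case $x(w),y(w)\le1/2$, and the path exists with probability $\frac12\cdot2x(w)\cdot2y(w)\le\mu(w)$.

Let $\sigma_j$ and $\mu_j$ be the averages of $\sigma$ and $\mu$ over the nodes of height $j$. Then $\sigma_1=1$.
An inner node $c$ contributes at most $\frac12\max\{x(c),y(c)\}=\frac12(\sigma(c)-\mu(c))$ to the value of $\sigma$ at its parent.
Hence $\sigma_{j+1}\le\sigma_j-\mu_j$ for $j<h$. Since also $\mu_h\le\sigma_h$, we get $\mu_1+\cdots+\mu_h\le1$, and the lemma follows. \qed
\end{proof}

Let $K=h2^h$. Form $G$ from $K$ disjoint copies of this tree by identifying, for every leaf, its $K$ copies.
Call the $2^h$ resulting nodes {\em terminals}. Any two terminals are joined by $K$ internally disjoint paths, one in each copy.
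The number of nodes is $n=2^h+K(2^h-1)\le h4^h\le8^h$, so $K\ge\sqrt n$ and $h\ge\frac13\log n$.

Let $D$ be any orientation of $G$. By Lemma~\ref{l:tree} and averaging, there are terminals $u,v$ such that at most $K/h=2^h$ copies
contain a directed $uv$-path. Every other directed $uv$-path passes through one of the remaining $2^h-2$ terminals. Therefore
\[
\kappa_D(u,v)\ <\ 2^{h+1}\ =\ 2K/h\ \le\ 6\,\kappa_G(u,v)/\log n .
\]
This proves Theorem~\ref{t:lower}.

\section{Conclusions and open problems}

We showed that one orientation can preserve all local node-connectivities up to a factor $O(\log^{12}n)$, and that a factor
$\Omega(\log n)$ must sometimes be lost. We have not determined the right power of $\log n$, and the exponent $12$ is unlikely to be
optimal. Does Theorem~\ref{t:main} hold with $\rho=O(\log n)$?

A second question is whether the dependence on $n$ can be replaced by a dependence on the connectivity.
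Is there a function $g$ such that every graph has an orientation with $\kappa_D(u,v)\ge k$ whenever $\kappa_G(u,v)\ge g(k)$?
This would extend the theorem of \cite{GJKV} to local connectivities. Theorem~\ref{t:main} shows that a polynomial in $k$ suffices when
$k\ge\log n$. The graphs of Section~\ref{s:lower} show that $g(k)=\Omega(k\log k)$ is necessary, so the linear bound conjectured by
Thomassen and Jackson cannot extend to a set of terminals.

Finally, we do not know a deterministic polynomial time algorithm for Theorem~\ref{t:main}.

\begin{thebibliography}{19}

\bibitem{BBY} H.~Bai, J.~Bang-Jensen, and J.~Yan.
Sharp connectivity thresholds for mixed rigidity packings and improved bounds for highly connected orientations of graphs.
arXiv:2609.24463, 2026.

\bibitem{BN} A.~Belgi and Z.~Nutov.
Preserving node connectivity: edge sampling, orientations and a question of Lov\'asz. arXiv:2612.34646, 2026.

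\bibitem{CK} J.~Chuzhoy and S.~Khanna.
An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design.
{\em Theory of Computing}, 8:401--413, 2012.

\bibitem{CKN} M.~Cygan, G.~Kortsarz, and Z.~Nutov.
Steiner forest orientation problems. In {\em ESA}, 2012. arXiv:1112.2273.

\bibitem{DP} R.~Duan and S.~Pettie.
Connectivity oracles for graphs subject to vertex failures. {\em SIAM J. Comput.}, 49(6), 2020.

\bibitem{DG} O.~Durand de Gevigney.
On Frank's conjecture on $k$-connected orientations. {\em J. Combin. Theory Ser. B}, 141, 2020. arXiv:1212.4086.

\bibitem{E+} M.~Elberfeld, V.~Bafna, I.~Gamzu, A.~Medvedovsky, D.~Segev, D.~Silverbush, U.~Zwick, and R.~Sharan.
On the approximability of reachability-preserving network orientations. {\em Internet Mathematics}, 7(4):209--232, 2011.

\bibitem{Fu} T.~Fukunaga.
Graph orientations with set connectivity requirements. {\em Discrete Mathematics}, 312, 2012.

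\bibitem{GJKV} D.~Garamv\"olgyi, T.~Jord\'an, C.~Kir\'aly, and S.~Vill\'anyi.
Highly connected orientations from edge-disjoint rigid subgraphs. {\em Forum of Mathematics, Pi}, 13:e11, 2025.

\bibitem{HM} R.~Hassin and N.~Megiddo.
On orientations and shortest paths. {\em Linear Algebra Appl.}, 114/115:589--602, 1989.

\bibitem{Kao} M.-Y.~Kao.
All graphs have cycle separators and planar directed depth-first search is in DNC.
In {\em Aegean Workshop on Computing}, LNCS 319, 1988.

\bibitem{KL} T.~Kir\'aly and L.~C.~Lau.
Approximate min-max theorems for Steiner rooted-orientations of graphs and hypergraphs.
{\em J. Combin. Theory Ser. B}, 98:1233--1252, 2008.

\bibitem{KS} Z.~Kir\'aly and Z.~Szigeti.
Simultaneous well-balanced orientations of graphs. {\em J. Combin. Theory Ser. B}, 96:684--692, 2006.

\bibitem{NW} C.~St.~J.~A.~Nash-Williams.
On orientations, connectivity and odd-vertex-pairings in finite graphs. {\em Canad. J. Math.}, 12:555--567, 1960.

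\bibitem{Se} P.~D.~Seymour.
Nowhere-zero 6-flows. {\em J. Combin. Theory Ser. B}, 30:130--135, 1981.

\bibitem{ST} D.~D.~Sleator and R.~E.~Tarjan.
A data structure for dynamic trees. {\em J. Comput. System Sci.}, 26:362--391, 1983.

\bibitem{T89} C.~Thomassen.
Configurations in graphs of large minimum degree, connectivity, or chromatic number.
{\em Ann. New York Acad. Sci.}, 555:402--412, 1989.

\bibitem{T15} C.~Thomassen.
Strongly 2-connected orientations of graphs. {\em J. Combin. Theory Ser. B}, 110:67--78, 2015.

\bibitem{Yo} D.~H.~Younger.
Integer flows. {\em J. Graph Theory}, 7:349--357, 1983.

\end{thebibliography}

\end{document}
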